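\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}

\title[Simplicial volume and Euler characteristic]{Aspherical $4$-manifolds\\ with vanishing simplicial volume\\ and non-zero Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether a closed aspherical manifold with vanishing simplicial volume must have vanishing Euler characteristic. A positive answer is known under several geometric assumptions, for instance for non-positively curved $4$-manifolds and for convex projective manifolds.

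We show that the answer is negative in every even dimension $n\geq 4$. More precisely, we construct a closed smooth aspherical $4$-manifold with positive Euler characteristic and non-zero signature whose bounded cohomology vanishes in every positive degree.

The construction rests on two results about topological pairs. The first one kills bounded cohomology by attaching finitely many cells, without destroying asphericity. The second one simplifies the boundary of an aspherical $4$-manifold until it becomes a fixed graph manifold.
\end{abstract}

\maketitle

\section{Introduction}
The simplicial volume was defined by Gromov in~\cite{Gromov} as a homotopy invariant substitute for the Riemannian volume. The main tools for computing it are Thurston's measure homology and bounded cohomology. That these theories recover exactly the seminorm of singular homology was proved by Gromov and L\"oh~\cite{Gromov,Loh} in the absolute case, and measure homology was then treated by Frigerio and Pagliantini~\cite{FP} for a wide class of pairs. Behind this foundational work lies the problem of understanding how much of the topology of an aspherical manifold is detected by such seminorms. Its best known instance is Gromov's question about the Euler characteristic. In this paper we answer that question in the negative, starting from the lowest possible dimension.

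\subsection{Simplicial volume and bounded cohomology}
All (co)homology groups have trivial real coefficients, and aspherical spaces are connected by definition. If $M$ is a closed connected oriented $n$-manifold, its \emph{simplicial volume} $\|M\|$ is the infimum of $\sum|a_i|$ over all singular cycles $\sum a_i\sigma_i$ that represent the fundamental class.

Let $\Lambda$ be a group, or more generally a monoid. Its \emph{bounded cohomology} $H^*_b(\Lambda)$ is the cohomology of the complex of bounded functions $f\colon\Lambda^n\to\R$, with differential
\begin{align*}
\delta f(x_0,\dots,x_n)={}&f(x_1,\dots,x_n)+\sum_{i=1}^n(-1)^if(x_0,\dots,x_{i-1}x_i,\dots,x_n)\\
&+(-1)^{n+1}f(x_0,\dots,x_{n-1}).
\end{align*}
A group is \emph{boundedly acyclic} if its bounded cohomology vanishes in every positive degree. The bounded cohomology of $M$ coincides with that of $\pi_1(M)$, and by the duality principle
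\begin{equation}\label{duality:eq}
H^n_b(\pi_1(M))=0\quad\Longrightarrow\quad\|M\|=0
\end{equation}
(see~\cite{Gromov} and~\cite[Section 5]{FP}).

\subsection{Simplicial volume vs.\ Euler characteristic}
The following problem is stated in~\cite[p.~232]{Asymptotic}.

\begin{quest}[Gromov]\label{gromov:quest}
Let $M$ be a closed oriented aspherical manifold. Does $\|M\|=0$ imply $\chi(M)=0$?
\end{quest}

The answer is positive for surfaces, and trivially so in odd dimensions. Much evidence has been collected in favour of a positive answer in general, and we refer to~\cite{LMR} for a survey. Sauer proved that the amenable covers in Gromov's Vanishing Theorem also force the $L^2$-Betti numbers of an aspherical manifold to vanish~\cite{Sauer}. Gromov's own strategy, based on the integral foliated simplicial volume, was pursued for example in~\cite{Schmidt,FLPS}. An inequality $|\chi(M)|\leq C\|M\|$ has recently been established by Kim and Wan for non-positively curved $4$-manifolds~\cite{KW}, and by Bucher, Francaviglia and Rago for manifolds with an immersed straightening, such as convex projective ones~\cite{BFR}. On the negative side, L\"oh, Moraschini and Raptis found counterexamples among aspherical spaces that are only homology equivalent to closed manifolds~\cite{LMR}.

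Our main result is proved in Section~\ref{main:sec}.

\begin{teo}\label{main:teo}
There exists a closed oriented smooth aspherical $4$-manifold $M$ such that:
\begin{enumerate}
\item $\pi_1(M)$ is boundedly acyclic, and in particular $\|M\|=0$;
\item the Euler characteristic of $M$ is positive and its signature is non-zero.
\end{enumerate}
\end{teo}

By taking products with hyperbolic surfaces we settle Question~\ref{gromov:quest} in all dimensions.

\begin{cor}\label{dim:cor}
A closed oriented aspherical $n$-manifold with vanishing simplicial volume and non-zero Euler characteristic exists if and only if $n$ is even and $n\geq4$.
\end{cor}

Further consequences, which concern $L^2$-Betti numbers, the integral foliated simplicial volume and the boundedness of the Euler class, are collected in Section~\ref{comparison:sec}. We will deduce Theorem~\ref{main:teo} from Theorems~\ref{complex:teo} and~\ref{cobordism:teo} below, whose proofs are independent of each other.

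\subsection{Universally aspherical pairs}
Both results involve the following notion.

\begin{defn}
A CW-pair $(K,R)$ is \emph{universally aspherical} if $Z\cup_R K$ is aspherical for every aspherical CW-complex $Z$ and every map $R\to Z$.
\end{defn}

We stress that the map $R\to Z$ need not be injective on fundamental groups. For a set $\calA$ we denote by $F(\calA)$ the free group on $\calA$ and by $R(\calA)$ the wedge of circles indexed by $\calA$.

\begin{defn}
Let $K$ be the $2$-complex of a presentation whose generators include $\calA$. We say that $K$ \emph{annihilates} $\calA$ if, for every group $\Gamma$, every homomorphism $\psi\colon\pi_1(K)\to\Gamma$ and every $n\geq1$, the restriction map
$$
H^n_b(\Gamma)\longrightarrow H^n_b(\langle\psi(\calA)\rangle)
$$
is zero.
\end{defn}

Sections~\ref{bounded:sec} and~\ref{finite:sec} are devoted to the proof of the following:

\begin{teo}\label{complex:teo}
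For every finite set $\calA$ there exists a finite presentation complex $K\supseteq R(\calA)$ such that $K$ annihilates $\calA$ and $(K,R(\calA))$ is universally aspherical.
\end{teo}

\subsection{Ascending cobordisms}
Our $4$-manifolds are piecewise linear, hence smoothable. If $Y_0,Y_1$ are closed connected oriented $3$-manifolds, a \emph{cobordism} from $Y_0$ to $Y_1$ is a compact connected oriented $4$-manifold $W$ with $\partial W=-Y_0\sqcup Y_1$. We write $\partial_-W=Y_0$ and $\partial_+W=Y_1$.

\begin{defn}
A cobordism $W$ is \emph{ascending} if $(W,\partial_-W)$ is universally aspherical and $\pi_1(\partial_+W)\to\pi_1(W)$ is surjective. A closed connected oriented $3$-manifold $Y_0$ is \emph{fillable} if it bounds a compact oriented aspherical $4$-manifold $N$ such that $\pi_1(Y_0)\to\pi_1(N)$ is surjective.
\end{defn}

In Section~\ref{cobordism:sec} we prove:

\begin{teo}\label{cobordism:teo}
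There exists a closed oriented aspherical $3$-manifold $Y$ with the following property. For every fillable $3$-manifold $Y_0$ there is an ascending cobordism from $Y_0$ to $Y$. Moreover, for every $c\in\R$ there are two such cobordisms with Euler characteristic greater than $c$ and with distinct signatures.
\end{teo}

Let us explain how these statements fit together. By thickening the complex of Theorem~\ref{complex:teo} we obtain an ascending cobordism that starts from $Y$ and annihilates a generating set of $\pi_1(Y)$. We have no control over its other end, but Theorem~\ref{cobordism:teo} leads from that end back to $Y$. The manifold $M$ is obtained by gluing the two ends of the composite. Universal asphericity shows that $M$ is aspherical. The surjectivity condition places $\pi_1(M)$ in the situation of an ascending HNN extension, so that its bounded classes are detected on the very subgroup where they have been killed.

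\begin{rem}
Several ingredients have earlier sources. Ascending HNN extensions were used to build finitely presented boundedly acyclic groups in~\cite{FFLM}, and a similar self-referential use of a Higman embedding appears in~\cite{OS}. Random labellings of graphs of large girth come from~\cite{Random}, and the averaging in Subsection~\ref{vanishing:sub} was suggested by the vanishing theorem for groups of tree automorphisms of~\cite{BM}. The injectivity in bounded cohomology of the map induced by a group epimorphism is established in the recent preprint~\cite{Convex}. Lemma~\ref{means:lem} is a version for monoids, for which we claim no novelty. Section~\ref{finite:sec} depends on Sapir's embedding theorem~\cite{Sapir}, which we combine with a variant of Higman's rope trick~\cite{Higman} and with the idea of ``noise'' from~\cite{Sapir,Wagner}. Finally, Section~\ref{cobordism:sec} starts from Davis' reflection construction~\cite{Davis}.
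\end{rem}

\section{Two criteria for asphericity}\label{criteria:sec}

\subsection{Graphs of spaces}
We will repeatedly use the following classical result.

\begin{teo}[{\cite[Theorem 1B.11]{Hatcher}}]\label{graph:teo}
Let a connected graph of spaces have aspherical CW-complexes as vertex and edge spaces, and suppose that its edge maps are $\pi_1$-injective. Then its total space is aspherical.
\end{teo}

When the edge spaces are wedges of circles, the total space is homotopy equivalent to the usual complex of an amalgam or of an HNN extension, with one $2$-cell for each free generator of an edge group.

Some properties of universally aspherical pairs are immediate from the definition. The notion only depends on the homotopy type of $K$ relative to $R$. If $(K,R)$ is universally aspherical, then so is $(R'\cup_RK,R')$ for every map $R\to R'$. If $(K',K)$ and $(K,R)$ are universally aspherical, then so is $(K',R)$. The property also passes to increasing unions. Finally, if $(K,R)$ is universally aspherical and $R$ is aspherical, then $K$ is aspherical.

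\subsection{Diagrammatic reducibility}
Let $\calK$ be a connected combinatorial $2$-complex. A \emph{spherical diagram} is a combinatorial map from a cellulated $2$-sphere to $\calK$. It is \emph{reduced} if it is locally injective away from the vertices. The complex $\calK$ is \emph{diagrammatically reducible} if it has no reduced spherical diagram.

\begin{teo}[{\cite[Theorem 2.4]{CT}}]\label{CT:teo}
If $\calK$ is diagrammatically reducible, then every finite subcomplex of its universal covering collapses to a graph.
\end{teo}

An \emph{inflation} of $\calK$ is a complex built as follows. Take an aspherical CW-complex $Z_v$ for every vertex $v$ of $\calK$, and join these spaces by one $1$-cell for every edge of $\calK$. Then add one $2$-cell for every $2$-cell of $\calK$, attached along the same sequence of edges, with arbitrary paths in the spaces $Z_v$ inserted between consecutive edges.

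\begin{lemma}\label{inflation:lem}
Every inflation $\calK'$ of a diagrammatically reducible complex $\calK$ is aspherical.
\end{lemma}
\begin{proof}
Collapsing the spaces $Z_v$ gives a map $\calK'\to\calK$. The pull-back of the universal covering $\widetilde\calK$ is a covering of $\calK'$ and an inflation of $\widetilde\calK$. Any sphere of dimension at least $2$ in $\calK'$ lifts to this covering, where it lies over a finite connected subcomplex of $\widetilde\calK$. By Theorem~\ref{CT:teo}, this subcomplex collapses to a graph. A free edge remains free in the inflation, so the same collapses can be performed there. What is left is a connected graph with aspherical spaces in place of its vertices, and this is aspherical by Theorem~\ref{graph:teo}.
\end{proof}

\section{Killing bounded cohomology}\label{bounded:sec}
Throughout this section and the next one we fix a finite set $\calA$. We first prove a version of Theorem~\ref{complex:teo} in which infinitely many relators are allowed.

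\begin{prop}\label{recursive:prop}
There exist a finite set $\calG\supseteq\calA$ and a computable sequence of words $\rho_1,\rho_2,\dots$ in $F(\calG)$ with the following property. The complex $K_\infty$ of the presentation $\langle\calG\mid\rho_1,\rho_2,\dots\rangle$ annihilates $\calA$, and $(K_\infty,R(\calA))$ is universally aspherical.
\end{prop}

\subsection{Lifting a group to means on a monoid}
The next lemma allows us to check the vanishing of a bounded class on a free monoid (compare~\cite{Convex}).

\begin{lemma}\label{means:lem}
Let $\pi\colon\Lambda\to G$ be a surjective homomorphism from a monoid to a group. Then $\pi^*\colon H^n_b(G)\to H^n_b(\Lambda)$ is injective for every $n$.
\end{lemma}
\begin{proof}
For $g\in G$ let $\calM_g$ be the set of means (that is, finitely additive probability measures) on $\Lambda$ that give mass $1$ to $\pi^{-1}(g)$. This set is non-empty, convex and weak$^*$ compact. The convolution
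$$
(\mu\nu)(h)=\int\Big(\int h(xy)\,d\nu(y)\Big)d\mu(x)
$$
is associative and sends $\calM_g\times\calM_{g'}$ to $\calM_{gg'}$. For fixed $\nu$, the map $\mu\mapsto\mu\nu$ is affine and continuous.

Let $I$ be a minimal non-empty closed left ideal of the semigroup $\calM_1$, and take $\nu\in I$. By minimality $I=\calM_1\nu$, so $I$ is convex. The map $\mu\mapsto\mu\nu$ therefore has a fixed point in $I$. Its fixed points in $I$ form a closed left ideal, so $\mu\nu=\mu$ for all $\mu,\nu\in I$. Let us fix $p\in I$. Then
\begin{equation}\label{idempotent:eq}
p\mu p=p\qquad\text{for every }\mu\in\calM_1.
\end{equation}
If $\mu,\mu'\in\calM_g$ and $\nu\in\calM_{g^{-1}}$, then~\eqref{idempotent:eq} gives
$$
p\mu p=p\mu\,p(\nu p\mu')p=p(\mu p\nu)p\,\mu'p=p\mu'p.
$$
Hence $m_g=p\mu p\in\calM_g$ does not depend on $\mu\in\calM_g$. It follows that $m_gm_{g'}=m_{gg'}$.

For a bounded $n$-cochain $b$ on $\Lambda$ we set
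$$
\Psi(b)(g_1,\dots,g_n)=\int\cdots\int b(x_1,\dots,x_n)\,dm_{g_n}(x_n)\cdots dm_{g_1}(x_1).
$$
The equality $m_gm_{g'}=m_{gg'}$ shows that $\Psi$ is a chain map. Since $m_g\in\calM_g$, the composition $\Psi\circ\pi^*$ is the identity.
\end{proof}

\subsection{Labelled graphs}
Let $a_1,\dots,a_r$ be the elements of $\calA\sqcup\calA^{-1}$, regarded as independent letters, and let $\Lambda$ be the free monoid on them. We write $|w|$ for the length of $w\in\Lambda$.

A \emph{labelled graph} consists of a finite non-empty set $\Omega$ with $r$ permutations $\omega\mapsto\omega a_i$, an integer $q>r$, and two functions $x,y\colon\Omega\to\Z/q$. We join $\omega$ to $\omega a_i$ by a directed path of length two, whose edges are labelled by the two letters of the word
$$
\lambda(\omega,a_i)=\xi_{x(\omega)+i}\ \eta_{y(\omega a_i)+i}.
$$
Here $\xi_s,\eta_s$, for $s\in\Z/q$, are $2q$ new letters. We denote the resulting graph by $\Theta$. The labels define a map $\lambda\colon\Theta\to R'$ to the wedge of $2q$ circles, and $\lambda$ is an immersion because $q>r$. A \emph{piece} is a reduced edge path in $R'$ that has two distinct lifts to $\Theta$.

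For $w\in\Lambda$ we denote by $\lambda(\omega,w)$ the label of the path that starts at $\omega$ and follows $w$, so that $\lambda(\omega,ww')=\lambda(\omega,w)\lambda(\omega w,w')$. Finally, $\mu^l$ denotes the uniform probability measure on the $q^{2l}$ words $\xi_{s_1}\eta_{t_1}\cdots\xi_{s_l}\eta_{t_l}$.

We need labelled graphs in which short labels carry almost no information, while long labels determine their position.

\begin{lemma}\label{label:lem}
Let $k\geq1$ and $m=3(4k+3)$. There exists a labelled graph such that:
\begin{enumerate}
\item the girth of $\Theta$ is at least $12m$, and every piece is shorter than $2m$;
\item if $|w|\leq k$ and $\omega$ is uniformly distributed in $\Omega$, then the law of $\lambda(\omega,w)$ is at $\ell^1$-distance at most $1/k$ from $\mu^{|w|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Free groups are residually finite, so there is a finite set with $r$ permutations whose graph has the required girth. For $q$ large, let $\Omega$ be a disjoint union of copies of this set such that $N=|\Omega|$ lies between $q^{2k+1}$ and $2q^{2k+1}$. We choose all the values of $x$ and $y$ independently and uniformly at random. Let us show that both conditions hold with probability tending to $1$ as $q\to\infty$.

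Consider two distinct lifts of a piece of length $2m$. Both are embedded, and they visit $\Omega$ at the same times. They are never at the same vertex at the same time, since $\lambda$ is an immersion. They thus contain equally labelled subpaths through vertices $\omega_1,\dots,\omega_m$ and $\omega'_1,\dots,\omega'_m$ of $\Omega$, with $\omega_j\neq\omega'_j$. There are at most $N^2(2r)^{2m}$ candidates for such a pair of subpaths. For a given candidate and each $j$, the equality of the labels prescribes the value of $x(\omega_j)-x(\omega'_j)$ or of $y(\omega_j)-y(\omega'_j)$. Each set $\{\omega_j,\omega_j'\}$ meets at most two of the others, so $m/3$ of these sets are pairwise disjoint. The probability that~(1) fails is therefore at most
$$
N^2(2r)^{2m}q^{-m/3}\leq 4(2r)^{2m}q^{-1}.
$$

By passing to prefixes, it suffices to prove~(2) for the $r^k$ words of length $k$. Let $w$ be one of them, and let $u$ be a word in the support of $\mu^k$. The path that follows $w$ from $\omega$ is embedded, so the event $\lambda(\omega,w)=u$ has probability $q^{-2k}$. The events associated to $\omega$ and $\omega'$ are independent unless the two paths meet, and for given $\omega$ this happens for at most $(k+1)^2$ values of $\omega'$. Hence the frequency of $u$ has mean $q^{-2k}$ and variance at most $(k+1)^2q^{-2k}/N$. The expected $\ell^1$-distance in~(2) is then at most
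$$
q^{2k}(k+1)q^{-k}N^{-1/2}\leq(k+1)q^{-1/2},
$$
and Markov's inequality concludes the proof.
\end{proof}

The conditions of Lemma~\ref{label:lem} can be checked by a finite computation. An exhaustive search therefore provides a computable sequence of labelled graphs, one for every $k\geq1$. Let $K_k$ be the presentation complex associated to the $k$-th graph, with generators $\calA$, $\xi_s$, $\eta_s$ ($s\in\Z/q$), $\theta_\omega$ ($\omega\in\Omega$), and with relations
\begin{equation}\label{cylinder:eq}
\theta_\omega\, a_i\,\theta_{\omega a_i}^{-1}=\lambda(\omega,a_i),\qquad\omega\in\Omega,\quad 1\leq i\leq r.
\end{equation}
On the left-hand side, the middle factor $a_i$ is read as an element of $F(\calA)$.

\begin{lemma}\label{Kk:lem}
The pair $(K_k,R(\calA))$ is universally aspherical.
\end{lemma}
\begin{proof}
Let $\calK$ be the mapping cone of $\lambda\colon\Theta\to R'$, with one triangle for every edge of $\Theta$. The complex $K_k$ is obtained from the double mapping cylinder of $R(\calA)\leftarrow\Theta\to R'$ by identifying its two vertices. Hence $Z\cup_{R(\calA)}K_k$ is homotopy equivalent to the wedge of a circle and an inflation of $\calK$, with $Z$ placed at the cone point. By Lemma~\ref{inflation:lem}, it suffices to show that $\calK$ is diagrammatically reducible.

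Suppose that a reduced spherical diagram exists. The triangles around each preimage of the cone point form a polygon, and these polygons cellulate the sphere. The boundary of a polygon follows a closed immersed path in $\Theta$, so its length is at least $12m$. No vertex of the new cellulation has valence one, because $\lambda$ is an immersion. An arc whose interior vertices have valence two receives a lift to $\Theta$ from each of its sides. These lifts are distinct since the diagram is reduced, so the arc is shorter than $2m$. After suppressing the vertices of valence two we get a cellulation of the sphere with valences at least three, all of whose faces have more than six sides. This contradicts Euler's formula.
\end{proof}

\subsection{The vanishing of restrictions}\label{vanishing:sub}
Let $K_*$ be the union of all the $K_k$, glued along $R(\calA)$. By Lemma~\ref{Kk:lem}, the pair $(K_*,R(\calA))$ is universally aspherical.

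\begin{lemma}\label{annihilate:lem}
The complex $K_*$ annihilates $\calA$.
\end{lemma}
\begin{proof}
We fix a homomorphism $\pi_1(K_*)\to\Gamma$ and use the same symbols for the generators and for their images. Let $G\leq\Gamma$ be the subgroup generated by $\calA$, and let $\pi\colon\Lambda\to G$ be the natural surjection. Take a bounded $n$-cocycle $f$ on $\Gamma$ with $n\geq1$ and $\|f\|_\infty\leq1$. By Lemma~\ref{means:lem}, it suffices to find a bounded primitive of $\pi^*f$.

Let us consider the $k$-th labelled graph. Given $\omega\in\Omega$ and $w_1,w_2,\dots\in\Lambda$, we set $\omega_j=\omega w_1\cdots w_j$ and $\lambda_j=\lambda(\omega_{j-1},w_j)$. By~\eqref{cylinder:eq} we have $\theta_{\omega_{j-1}}\pi(w_j)=\lambda_j\theta_{\omega_j}$. We define two cochains on $\Lambda$ by
\begin{align*}
f_k(w_1,\dots,w_n)&=\frac1{|\Omega|}\sum_{\omega}f(\lambda_1,\dots,\lambda_n),\\
h_k(w_1,\dots,w_{n-1})&=\frac1{|\Omega|}\sum_{\omega}\sum_{j=0}^{n-1}(-1)^j
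f\big(\lambda_1,\dots,\lambda_j,\theta_{\omega_j},\pi(w_{j+1}),\dots,\pi(w_{n-1})\big).
\end{align*}
Take the alternating sum, for $0\leq j\leq n$, of the identities
$$
\delta f\big(\lambda_1,\dots,\lambda_j,\theta_{\omega_j},\pi(w_{j+1}),\dots,\pi(w_n)\big)=0,
$$
and average it over $\omega$. Since $\omega\mapsto\omega w_1$ is a permutation, the usual cancellations in a prism give
$$
\pi^*f-f_k=\delta h_k,\qquad\|h_k\|_\infty\leq n.
$$

Next, the formula
$$
u_k(l_1,\dots,l_n)=\int f\,d(\mu^{l_1}\otimes\cdots\otimes\mu^{l_n})
$$
defines a cocycle on the additive monoid $\N$, because the convolution of $\mu^l$ and $\mu^{l'}$ is $\mu^{l+l'}$. By applying an invariant mean of $\N$ to the first variable of $u_k$ we obtain a cochain $c_k$ with $\delta c_k=u_k$ and $\|c_k\|_\infty\leq1$. Let $\ell\colon\Lambda\to\N$ be the length homomorphism. By Lemma~\ref{label:lem}-(2), the cochains $f_k$ and $\ell^*u_k$ differ by at most $1/k$ on every tuple with $|w_1|+\dots+|w_n|\leq k$.

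The cochains $b_k=h_k+\ell^*c_k$ thus satisfy $\|b_k\|_\infty\leq n+1$, and $\delta b_k$ converges pointwise to $\pi^*f$. Any pointwise limit of a subsequence of $(b_k)$ is a bounded primitive of $\pi^*f$.
\end{proof}

\subsection{Proof of Proposition~\ref{recursive:prop}}
Let $g_1,g_2,\dots$ be a computable list of the generators of $K_*$ that are not in $\calA$. We add three generators $t,t_1,t_2$, we set $d_j=t_1^jt_2t_1^{-j}$, and we add the relations
$$
t^{-1}d_jt=g_jd_j,\qquad j\geq1.
$$
Let $R(\calA)\to Z$ be a map to an aspherical complex. In $\pi_1(Z\cup K_*)*F(t_1,t_2)$, each of the families $(d_j)$ and $(g_jd_j)$ freely generates a free group, as one sees by projecting to $F(t_1,t_2)$. By Theorem~\ref{graph:teo}, the enlarged complex is still universally aspherical relative to $R(\calA)$. It annihilates $\calA$ because it contains $K_*$.

We now cancel each $g_j$ against the $j$-th new relation. This does not change the homotopy type relative to $R(\calA)$, and leaves a presentation with generating set $\calG=\calA\cup\{t,t_1,t_2\}$ and with a computable sequence of relators.\qed

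\section{From recursive to finite presentations}\label{finite:sec}
A presentation is \emph{aspherical} if its $2$-complex is. As in~\cite{Sapir}, in the following statement relators are cyclically reduced, are not proper powers, and are distinct up to inversion and cyclic permutation.

\begin{teo}[{\cite[Theorem 1.1]{Sapir}}]\label{sapir:teo}
A group that has an aspherical presentation with finitely many generators and a recursive set of relators embeds into a group that has a finite aspherical presentation.
\end{teo}

We cannot simply apply this theorem to $K_\infty$, since it says nothing about what happens when an arbitrary $Z$ is attached. We will apply it instead to an auxiliary group, which is connected to $K_\infty$ only through free subgroups that survive for every choice of $Z$.

\subsection{Two free subgroups}
Let $\calG$, $\rho_i$ and $K_\infty$ be as in Proposition~\ref{recursive:prop}. We introduce the finite alphabets
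$$
\calX=\{y\}\cup\{x_g,x'_g\mid g\in\calG\sqcup\calG^{-1}\},\qquad\calL=\calX\cup\{b_1,b_2\}.
$$
Let $B=F(b_1,b_2)$, and let $Q$ be the free group on letters $q_l$, $l\in\calL$. We fix an injective homomorphism $v\colon Q\to B$ that sends every $q_l$ to a positive word. For example, one may use distinct words of the form $b_1^jb_2b_1^j$.

Let $K_0$ be the finite presentation complex whose generators are $\calG$, $\calL$, the $q_l$ and two more letters $z_1,z_2$, and whose relations are
\begin{align}
q_l\,b_j\,q_l^{-1}&=b_j&&(l\in\calL,\ j=1,2),\label{rel1:eq}\\
q_l\,x\,q_l^{-1}&=x\,v(q_l)&&(l\in\calL,\ x\in\calX),\label{rel2:eq}\\
g&=y\,x_g\,y\,x'_g&&(g\in\calG\sqcup\calG^{-1}).\label{rel3:eq}
\end{align}

\begin{lemma}\label{noise:lem}
The pair $(K_0,R(\calG))$ is universally aspherical.
\end{lemma}
\begin{proof}
The relations~\eqref{rel1:eq} give an aspherical presentation of $Q\times B$. Let $\Delta\colon Q\to Q\times B$ be the embedding $\Delta(q)=v(q)q$. Since $v$ is injective, $Q\cap\Delta(Q)$ is trivial. Relation~\eqref{rel2:eq} may be rewritten as $x^{-1}q_lx=\Delta(q_l)$.

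By adding only the letter $y$ and its relations we obtain an aspherical complex $K_y$, whose fundamental group $\Pi$ is an HNN extension of $Q\times B$. By Britton's Lemma, the subgroups $Q$ and $y^{-1}\Delta(Q)y$ generate their free product in $\Pi$. The same then holds for $\Delta(Q)$ and $yQy^{-1}$.

Let $R(\calG)\to Z$ be a map to an aspherical complex. We use~\eqref{rel3:eq} to eliminate $x'_g$. The relations~\eqref{rel2:eq} for $x_g$ and $x'_g$ become
$$
x_g^{-1}\,q_l\,x_g=\Delta(q_l),\qquad
x_g^{-1}\big(y^{-1}g\,\Delta(q_l)\,g^{-1}y\big)x_g=y\,q_l\,y^{-1}.
$$
They say that $x_g$ conjugates one homomorphism $Q*Q\to\pi_1(Z)*\Pi$ to another. We have just seen that both homomorphisms are injective after projection to $\Pi$, so they are injective. Therefore $Z\cup K_0$ is homotopy equivalent to a graph of spaces as in Theorem~\ref{graph:teo}, with the single vertex space $Z\vee K_y\vee R(\{z_1,z_2\})$ and one edge for every $g$.
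\end{proof}

Let $E=Q*F(z_1,z_2)$. We define two homomorphisms $\alpha,\beta\colon E\to\pi_1(K_0)$ by
$$
\alpha(q_l)=q_l\,l^{-1},\qquad\beta(q_l)=q_l,\qquad\alpha(z_j)=\beta(z_j)=z_j.
$$
Killing $\calG$ and $\calL$ gives a common left inverse of $\alpha$ and $\beta$, which extends over any connected complex attached along $R(\calG)$. Hence $\alpha$ and $\beta$ remain injective after any such attachment.

\begin{lemma}\label{hydra:lem}
There is a computable sequence of positive words $s_1,s_2,\dots\in E$, with $|s_i|\geq i$, that freely generates a subgroup $S\leq E$ and is such that $\alpha(s_i)^{-1}\beta(s_i)$ is conjugate to $\rho_i$ in $\pi_1(K_0)$.
\end{lemma}
\begin{proof}
By~\eqref{rel3:eq}, each $\rho_i$ is equal in $\pi_1(K_0)$ to a positive word in $\calL$. If $w=lw'$ is a non-empty positive word, then
$$
\alpha(q_l)\,w\,\beta(q_l)^{-1}=q_l\,w'q_l^{-1}.
$$
The right-hand side equals the positive word obtained from $w'$ by inserting $v(q_l)$ after each letter of $\calX$. Associate to a positive word the number of its letters in $\calX$ and the length of its longest prefix in $b_1,b_2$. The operation above decreases this pair in the lexicographic order, so after finitely many steps we reach the empty word. In this way we compute a positive word $p_i\in Q$ such that $\rho_i=\alpha(p_i)^{-1}\beta(p_i)$.

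We set $s_i=p_i\,z_1^iz_2z_1^i$. These elements form a free family, since their projections to $F(z_1,z_2)$ do.
\end{proof}

\subsection{The finite complex}
Let $D=E*_SE$ be the double of $E$ along $S$. It has a presentation whose generators are two copies of the basis of $E$ and whose relators identify the two copies of each $s_i$. The complex $K_D$ of this presentation is aspherical by Theorem~\ref{graph:teo}, and the set of relators is recursive because $|s_i|\geq i$. By Theorem~\ref{sapir:teo}, the group $D$ embeds into $V=\pi_1(K_V)$ for some finite aspherical presentation complex $K_V$. The two factors of $D$ provide embeddings $\iota,\iota'\colon E\to V$, which coincide on $S$ and satisfy $\iota(E)\cap\iota'(E)=\iota(S)$.

We take three copies $V_1,V_2,V_3$ of $V$, with embeddings $\iota_j,\iota'_j\colon E\to V_j$. Let $K$ be obtained from the wedge of $K_0$ and three copies of $K_V$ by adding, for every basis element $e$ of $E$, the relations
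\begin{align}
\alpha(e)&=\iota_1(e),&\beta(e)&=\iota_2(e),\label{rope1:eq}\\
\iota'_1(e)&=\iota_3(e),&\iota'_2(e)&=\iota'_3(e).\label{rope2:eq}
\end{align}
Then $K$ is a finite presentation complex containing $R(\calA)$.

\subsection{Proof of Theorem~\ref{complex:teo}}
For $s\in S$, the following equalities hold in $\pi_1(K)$:
$$
\alpha(s)=\iota_1(s)=\iota_1'(s)=\iota_3(s)=\iota'_3(s)=\iota'_2(s)=\iota_2(s)=\beta(s).
$$
By Lemma~\ref{hydra:lem}, every $\rho_i$ is trivial in $\pi_1(K)$. The identity of $\calG$ thus extends to a homomorphism $\pi_1(K_\infty)\to\pi_1(K)$, and so $K$ annihilates $\calA$.

Let now $R(\calA)\to Z$ be a map to an aspherical complex. By Proposition~\ref{recursive:prop} and Lemma~\ref{noise:lem}, the complex
$$
Z_1=(Z\cup_{R(\calA)}K_\infty)\cup_{R(\calG)}K_0
$$
is aspherical, and we know that $\alpha,\beta$ embed $E$ into $\pi_1(Z_1)$. We add to $Z_1$ the first two copies of $K_V$ and the cells~\eqref{rope1:eq}. By Theorem~\ref{graph:teo}, the resulting complex $Z_2$ is aspherical, and
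$$
\pi_1(Z_2)=V_1*_E\big(\pi_1(Z_1)*_EV_2\big).
$$
In this group $\rho_i=1$, so $\alpha$ and $\beta$ coincide on $S$. Hence $\iota'_1$ and $\iota'_2$ coincide on $S$, and define a homomorphism $D\to\pi_1(Z_2)$.

This homomorphism is injective. Indeed, $\iota'_1(E\setminus S)$ lies in $V_1\setminus\iota_1(E)$. Similarly, $\iota'_2(E\setminus S)$ lies in $V_2\setminus\iota_2(E)$, so it is disjoint from $\pi_1(Z_1)$ and in particular from $\alpha(E)$. An alternating product of elements of these two sets is therefore a reduced word in the outer amalgam displayed above.

We realize $D\to\pi_1(Z_2)$ by a specific cellular map $K_D\to Z_2$. By~\eqref{rope1:eq} and Lemma~\ref{hydra:lem}, the loop $\iota'_1(s_i)^{-1}\iota'_2(s_i)$ is freely homotopic to $\rho_i$ through a homotopy that avoids all the open $2$-cells of $K_\infty$. On the $i$-th $2$-cell of $K_D$ we use this homotopy, capped off with the cell of $\rho_i$. Let $Z_3$ be the reduced double mapping cylinder of $Z_2\leftarrow K_D\to K_V$, where the target on the right is the third copy of $K_V$. Then $Z_3$ is aspherical by Theorem~\ref{graph:teo}.

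The cylinders over the edges of $K_D$ are precisely the cells~\eqref{rope2:eq}. Thus $Z_3$ is obtained from $Z\cup K$ by adding, for every $i$, the $2$-cell of $\rho_i$ and the $3$-cell lying over the $i$-th $2$-cell of $K_D$. The inclusion $Z\cup K\hookrightarrow Z_3$ induces an isomorphism on fundamental groups, since every $\rho_i$ is already trivial in $\pi_1(K)$. In the relative cellular chain complex of the universal coverings, the boundary of a lift of the $i$-th $3$-cell is, up to sign, a single lift of the cell of $\rho_i$. This chain complex is acyclic over $\Z$, so the inclusion is a homotopy equivalence. We conclude that $Z\cup K$ is aspherical.\qed

\section{Cobordisms to a fixed graph manifold}\label{cobordism:sec}
In this section we prove Theorem~\ref{cobordism:teo}. We fix a fillable $3$-manifold $Y_0$ and a filling $N$ as in the definition. We first construct an ascending cobordism from $Y_0$ to a graph manifold with many Seifert pieces. Then we merge these pieces, and finally we get rid of their genus. The last two steps are based on the following:

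\begin{lemma}\label{gluing:lem}
Let $X$ be an ascending cobordism, and let $G\subseteq\partial_+X$ be a compact $3$-dimensional submanifold. Let $E$ be a compact oriented aspherical $4$-manifold with $\partial E=-G\cup G'$, where $G\cap G'=\partial G=\partial G'$. Suppose that:
\begin{enumerate}
\item every component of $G$ is aspherical, and is $\pi_1$-injective both in $E$ and in the quotient space $X/\partial_-X$;
\item $G'$ is connected and $\pi_1(G')\to\pi_1(E)$ is surjective.
\end{enumerate}
Then $X\cup_GE$ is an ascending cobordism.
\end{lemma}
\begin{proof}
Let $\partial_-X\to Z$ be a map to an aspherical complex. The aspherical space $Z\cup X$ maps to $X/\partial_-X$, so the components of $G$ are $\pi_1$-injective in it. By Theorem~\ref{graph:teo}, $Z\cup X\cup E$ is aspherical.

Let $Y'=(\partial_+X\setminus G)\cup G'$, and take a path in $X\cup E$ with endpoints in $Y'$. Its subpaths in $X$ can be pushed into $\partial_+X$. The resulting path is a concatenation of paths in $Y'$ and of paths in $E$ with endpoints in $G'$, and the latter can be pushed into $G'$. Hence $Y'$ is connected and $\pi_1(Y')\to\pi_1(X\cup E)$ is surjective.
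\end{proof}

\subsection{Reflecting and drilling}
Let $L$ be the barycentric subdivision of a triangulation of $Y_0$, and let $\calT$ be the set of its tetrahedra. We give the colours $1,2,3,4$ to the barycentres of the simplices of dimension $0,2,1,3$ respectively. With this choice, every edge with colours $\{1,2\}$ lies in exactly four tetrahedra, corresponding to two choices for the vertex of colour $3$ and two independent choices for the vertex of colour $4$. The analogous statement holds for the edges with colours $\{3,4\}$. A tetrahedron is \emph{positive} if the order of its colours agrees with the orientation of $Y_0$, and \emph{negative} otherwise. Adjacent tetrahedra have opposite signs.

We set $U=([-1,1]^4\times\calT)/\!\sim$, where $(x,\tau)\sim(x,\tau')$ if $\tau$ and $\tau'$ have the same vertex of colour $i$ for every $i$ such that $|x_i|<1$. This is a cube complex with $16$ vertices, each with link $L$, and it is a PL $4$-manifold away from the vertices. We orient it by giving to each cube the standard orientation multiplied by the sign of its tetrahedron.

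Let $A=[-1,1]^2\setminus(-\frac12,\frac12)^2$, and let $C$ be the inner boundary circle of $A$. We denote by $\widehat X_1\subseteq U$ the image of $A\times A\times\calT$. Its boundary is
\begin{equation}\label{boundary:eq}
(C\times\Sigma_1)\cup(\Sigma_2\times C),
\end{equation}
where $\Sigma_1$ and $\Sigma_2$ are compact surfaces, each made of one copy of $A$ for every tetrahedron. The two parts meet along the tori $C\times C\times\{\tau\}$. The components of $\Sigma_1$ correspond to the edges of $L$ with colours $\{1,2\}$, and those of $\Sigma_2$ to the edges with colours $\{3,4\}$. Each component consists of four copies of $A$, and is a torus with four holes.

We remove from $\widehat X_1$ small open conical neighbourhoods of the $16$ vertices. This creates $16$ boundary components, half of which are copies of $Y_0$ and half of $-Y_0$. We keep one copy of $-Y_0$ and fill the other fifteen with copies of $\pm N$. Let $X_1$ be the resulting oriented $4$-manifold, so that $\partial_-X_1=Y_0$ and $\partial_+X_1$ is given by~\eqref{boundary:eq}. Collapsing the copies of $N$ gives a map $X_1/Y_0\to\widehat X_1$.

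\begin{lemma}\label{X1:lem}
The manifold $X_1$ is an ascending cobordism.
\end{lemma}
\begin{proof}
Cutting every factor $[-1,1]$ at $\pm\frac12$ decomposes $U$ into $16$ cones over $Y_0$ and one $j$-handle for every $j$-cube, $j\geq1$. The subspace $\widehat X_1$ is the union of the cones, of all the $1$-handles, and of those $2$-handles that have one direction in $\{1,2\}$ and one in $\{3,4\}$. Let $\calK\subseteq U$ be the connected square complex formed by the corresponding cubes.

The vertex links of $\calK$ are bipartite subgraphs of $L$, so they have girth at least four. A reduced spherical diagram over $\calK$ would be a cellulation of the sphere by squares with all valences at least four, which is impossible. For any map from $Y_0$ to an aspherical complex $Z$, the space $Z\cup X_1$ is homotopy equivalent to an inflation of $\calK$, with $Z$ at one vertex and $N$ at the others. It is therefore aspherical by Lemma~\ref{inflation:lem}.

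Before the fillings, our manifold is connected and is obtained from $16$ collars by attaching handles of index $1$ and $2$. Dually, it is obtained from a collar of $\partial_+X_1$ by attaching handles of index $2$ and $3$. Hence $\partial_+X_1$ is connected and carries the whole fundamental group. This remains true after the fillings, because $\pi_1(Y_0)\to\pi_1(N)$ is surjective.
\end{proof}

The diagonals of $[-1,1]^2$ cut $A$ into four quadrilaterals. We declare them to be unit squares, so that $A$ is isometric to $C\times[0,1]$, with $C$ of length $4$. This turns $\widehat X_1$ into a cube complex, and $\Sigma_1,\Sigma_2$ into square complexes.

\begin{lemma}\label{cat:lem}
The complex $\widehat X_1$ is locally {\rm CAT(0)}.
\end{lemma}
\begin{proof}
The surfaces $\Sigma_1,\Sigma_2$ have geodesic boundary and angle $4\pi$ at their interior vertices, so they are locally CAT(0). The two parts of~\eqref{boundary:eq} have neighbourhoods that are metric products $C\times[0,1)\times\Sigma_1$ and $\Sigma_2\times C\times[0,1)$. These neighbourhoods contain every vertex of $\widehat X_1$ except for the $16$ vertices of $U$.

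At a vertex of $U$, each copy of $A\times A$ contributes to the link the join of two paths of length two. Thus the link is obtained from $L$ by stellar subdivision of all the edges with colours $\{1,2\}$ or $\{3,4\}$. A barycentric subdivision is flag, and subdividing an edge of a flag complex gives a flag complex. We conclude by Gromov's link condition~\cite[Theorem II.5.20]{BH}.
\end{proof}

Recall that a local isometry between compact connected locally CAT(0) spaces is $\pi_1$-injective~\cite[Proposition II.4.14]{BH}. In particular, the components of $C\times\Sigma_1$ are $\pi_1$-injective in $\widehat X_1$, hence in $X_1/Y_0$.

\subsection{Merging the Seifert pieces}
Let $T$ be the model four-holed torus made of copies $A_{00},A_{01},A_{10},A_{11}$ of $A$, with coordinates $(x_3,x_4)$. Two copies are glued along $x_3=\pm1$ if they differ only in the first index, and along $x_4=\pm1$ if they differ only in the second. We orient $A_{ij}$ by the sign $(-1)^{i+j}$.

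Let $T_1,\dots,T_p$ be the components of $\Sigma_1$. We identify each of them with $T$ by choosing which of its two positive tetrahedra receives the label $00$. The other one then receives the label $11$. Let us fix one edge of $L$ with colours $\{3,4\}$. The two positive tetrahedra around it belong to distinct components of $\Sigma_1$, so we may arrange that they receive distinct labels.

Let $P$ be a compact connected oriented surface of genus $\gamma\geq1$ with boundary circles $\partial_0P,\dots,\partial_pP$. We identify each of them with $C$, oriented as the boundary of the inner square. We glue $P\times T$ to $X_1$ by identifying $\partial_jP\times T$ with $C\times T_j$ for $j=1,\dots,p$. The result is an oriented manifold $X_2$, which is an ascending cobordism by Lemma~\ref{gluing:lem}. We have
\begin{equation}\label{top2:eq}
\partial_+X_2=(\partial_0P\times T)\cup(\Sigma\times C).
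\end{equation}
Here $\Sigma$ is the union of $\Sigma_2$ and of four copies $P_{00},P_{01},P_{10},P_{11}$ of $P$, one for each boundary circle of $T$.

The surface $\Sigma$ is connected. Indeed, each of its components contains a component of $\Sigma_2$, hence it contains $P_{00}$ or $P_{11}$. These two copies lie in the same component by our choice of labels. Moreover, $\Sigma$ has genus $g\geq4\gamma$ and four boundary circles, each identified with $C$. It is oriented by the sign $(-1)^{i+j}$ on $P_{ij}$.

\begin{lemma}\label{injective:lem}
The submanifold $\Sigma\times C$ is $\pi_1$-injective in $X_2/Y_0$.
\end{lemma}
\begin{proof}
We give $P$ a hyperbolic metric with geodesic boundary circles of length $4$. The space $\widehat X_2=\widehat X_1\cup(P\times T)$ is obtained by gluing compact locally CAT(0) spaces along isometric locally convex subspaces. It is therefore locally CAT(0)~\cite[Proposition II.11.6]{BH}. The product collars of $\Sigma_2\times C$ and of $P\times\partial T$ fit together into a metric product $\Sigma\times C\times[0,1)$. Hence $\Sigma\times C\to\widehat X_2$ is a local isometry, and is $\pi_1$-injective. This map factors through $X_2/Y_0$.
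\end{proof}

\subsection{Removing the genus}
The manifold~\eqref{top2:eq} now depends only on $g$. To eliminate this last parameter we use the familiar fact that a single $3$-manifold may have fibres of unbounded genus.

\begin{lemma}\label{fibre:lem}
There exists a compact oriented $3$-manifold $J$, with a fixed identification of $\partial J$ with four copies of $S^1\times S^1$, that has the following property. For every $g\geq2$, the manifold $J$ fibres over $S^1$ with connected fibre of genus $g$, and the fibration restricts on each boundary torus to the projection onto the first factor.
\end{lemma}
\begin{proof}
Let $F$ be a closed oriented surface of genus $2$. Choose a smooth map $u\colon F\to S^1=\R/\Z$ that restricts to the first projection on a non-separating annulus $S^1\times[0,1]\subseteq F$. Take disjoint discs $D_1,\dots,D_4$ in the interior of $[0,1]\times S^1$, and let $J$ be obtained from $F\times S^1$ by removing the interiors of the solid tori $S^1\times D_j$.

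The map $(x,\vartheta)\mapsto u(x)+(g-1)\vartheta$ is a fibration of $F\times S^1$ over $S^1$. Since $u$ is $\pi_1$-surjective, the fibre is a connected covering of $F$ of degree $g-1$, so it has genus $g$. Near $S^1\times D_j$ the fibration has the form $(s,z)\mapsto s+(g-1)\vartheta(z)$, and $\vartheta$ lifts to a real function near $D_j$. An isotopy in the $s$-direction therefore turns the fibration into $(s,z)\mapsto s$ on each $S^1\times D_j$, and we may restrict it to $J$.
\end{proof}

Once and for all, we match the four boundary circles of the fibre of $J$ with the four oriented circles $\partial_0P_{ij}$. This matching does not depend on $g$, and it extends to an orientation-preserving homeomorphism between the fibre of genus $g$ and $\Sigma$. In this way $J$ becomes the mapping torus of a homeomorphism $\varphi$ of $\Sigma$ that fixes $\partial\Sigma$ pointwise, and the induced product structure on $\partial J$ is the fixed one.

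Let $B$ be an oriented surface of genus $5$ with three boundary circles, the first of which is identified with $C$. The handles of $B$ will only be used for the signature. Let $E\to B$ be the bundle with fibre $\Sigma$, trivialized along $\partial\Sigma$, whose monodromy is trivial on the handles and is equal to $1,\varphi,\varphi^{-1}$ on the three boundary circles. Then
$$
\partial E=(\Sigma\times C)\cup G',\qquad G'=(\partial\Sigma\times B)\cup J\cup(-J).
$$
The manifold $G'$ is connected. It contains a fibre and a section of $E$, so $\pi_1(G')\to\pi_1(E)$ is surjective. Also, $\Sigma\times C$ is $\pi_1$-injective in $E$. By Lemmas~\ref{gluing:lem} and~\ref{injective:lem},
$$
X=X_2\cup_{\Sigma\times C}E
$$
is an ascending cobordism from $Y_0$ to
$$
Y=(C\times T)\cup(\partial\Sigma\times B)\cup J\cup(-J).
$$

\subsection{Proof of Theorem~\ref{cobordism:teo}}
In the last formula $\partial\Sigma$ consists of four copies of $C$. The pieces of $Y$, their orientations and their gluing maps are thus independent of $Y_0$, $L$ and $\gamma$. The pieces are aspherical and have $\pi_1$-injective boundary tori, so $Y$ is aspherical. This proves the first assertion.

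Both $P\times T$ and $E$ are attached along manifolds with zero Euler characteristic. Hence
$$
\chi(X)=\chi(X_1)+\chi(P)\chi(T)+\chi(\Sigma)\chi(B),
$$
which tends to $+\infty$ with $\gamma$.

It remains to change the signature. By~\cite{BK}, there is a surface bundle with closed fibre of genus $3$ and closed base of genus $5$ that has signature $4$ and admits a section of self-intersection zero. Let $\Sigma_*$ and $B_*$ be surfaces of genus $3$ and $5$ with one boundary circle. By removing neighbourhoods of the section and of a fibre we obtain a bundle $E_*$ over $B_*$ with fibre $\Sigma_*$, whose boundary is identified fibrewise with $\partial(\Sigma_*\times B_*)$. By Novikov additivity, the signatures of $E_*$ and $\Sigma_*\times B_*$ differ by $4$.

The interior of $E$ contains a product subbundle $\Sigma_*\times B_*$. Replacing it with $E_*$ gives another bundle $E'$ over $B$ with fibre $\Sigma$ and with the same boundary as $E$. Lemma~\ref{gluing:lem} applies to $E'$ as well. The ascending cobordism $X'=X_2\cup E'$ from $Y_0$ to $Y$ has the same Euler characteristic as $X$, and by Novikov additivity it has a different signature.\qed

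\section{Closing up the cobordism}\label{main:sec}
We need one more fact from bounded cohomology. A subgroup $H\leq\Gamma$ is \emph{co-amenable} if $\Gamma/H$ carries a $\Gamma$-invariant mean.

\begin{prop}[\cite{MP}]\label{coamenable:prop}
If $H$ is co-amenable in $\Gamma$, then the restriction map $H^n_b(\Gamma)\to H^n_b(H)$ is injective for every $n$.
\end{prop}

\subsection{The construction of $M$}
A composition of ascending cobordisms is ascending. Moreover, if $Y_0$ is fillable and there is an ascending cobordism from $Y_0$ to $Y_1$, then gluing this cobordism to a filling shows that $Y_1$ is fillable. Let $Y$ be the manifold of Theorem~\ref{cobordism:teo}. Since $S^3$ is fillable, so is $Y$.

We choose a finite set $\calA$ and a $\pi_1$-surjective map $R(\calA)\to Y$, and we take $K$ as in Theorem~\ref{complex:teo}. To the upper end of $Y\times[0,1]$ we attach an orientable $1$-handle for every generator of $K$ outside $\calA$. We then attach a $2$-handle for every relator, along disjoint knots in the prescribed free homotopy classes and with arbitrary framings. The resulting manifold $W_0$ is homotopy equivalent to $Y\cup_{R(\calA)}K$ relative to $Y$, so $(W_0,Y)$ is universally aspherical. The dual handles have index $2$ and $3$, so the other boundary of $W_0$ is connected and carries $\pi_1(W_0)$. Thus $W_0$ is an ascending cobordism, and $\partial_+W_0$ is fillable.

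Theorem~\ref{cobordism:teo} now provides an ascending cobordism $X$ from $\partial_+W_0$ to $Y$. The composition $W=W_0\cup X$ is an ascending cobordism from $Y$ to itself. Since the Euler characteristic and the signature are additive, we may choose $X$ so that $W$ has positive Euler characteristic and non-zero signature. We define $M$ by gluing $\partial_+W$ to $\partial_-W$.

\subsection{Proof of Theorem~\ref{main:teo}}
The manifold $M$ is closed, connected and oriented, and it has the same Euler characteristic and signature as $W$.

Since $Y$ is aspherical and $(W,Y)$ is universally aspherical, the composition of any finite number of copies of $W$ is aspherical. The infinite cyclic covering of $M$ dual to $Y$ is an increasing union of such compositions. Hence $M$ is aspherical.

Let $\Gamma=\pi_1(M)$, and let $H\leq H^+\leq\Gamma$ be the images of $\pi_1(\partial_-W)$ and of $\pi_1(W)$. By van Kampen's Theorem, $\Gamma$ is generated by $H^+$ and by an element $t$ such that $tHt^{-1}$ is the image of $\pi_1(\partial_+W)$. Since $W$ is ascending, this image is the whole of $H^+$. Therefore
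$$
H\subseteq tHt^{-1},\qquad\Gamma=\langle H,t\rangle.
$$
It follows that $H$ fixes the point $t^jH\in\Gamma/H$ for every $j\geq0$. The probability measures $\frac1k\sum_{j=0}^{k-1}\delta_{t^jH}$ are $H$-invariant, and $t$ moves the $k$-th of them by at most $2/k$ in the $\ell^1$-norm. Any of their weak$^*$ accumulation points is a $\Gamma$-invariant mean. By Proposition~\ref{coamenable:prop}, the restriction $H^n_b(\Gamma)\to H^n_b(H)$ is injective.

On the other hand, the map $K\to W_0\to M$ induces a homomorphism $\psi\colon\pi_1(K)\to\Gamma$ with $\langle\psi(\calA)\rangle=H$. Since $K$ annihilates $\calA$, the same restriction map is zero for every $n\geq1$. Hence $\Gamma$ is boundedly acyclic, and $\|M\|=0$ by~\eqref{duality:eq}.\qed

\subsection{Proof of Corollary~\ref{dim:cor}}
Closed manifolds of odd dimension have zero Euler characteristic, a point has simplicial volume $1$, and a closed oriented aspherical surface $F$ satisfies $\|F\|=2|\chi(F)|$. Conversely, let $n=4+2j$, and let $F$ be a closed oriented hyperbolic surface. Then $M\times F^j$ is aspherical and has Euler characteristic $\chi(M)\chi(F)^j\neq0$. By the product inequality~\cite{Gromov}, we have $\|M\times F^j\|\leq\binom n4\|M\|\,\|F^j\|=0$.\qed

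\section{A comparison with the known approaches}\label{comparison:sec}
Let $M$ be as in Theorem~\ref{main:teo}. We record what this example says about the strategies that have been proposed for Question~\ref{gromov:quest}.

\subsection{$L^2$-Betti numbers and integral foliated simplicial volume}
Gromov also asked whether $\|M\|=0$ forces all the $L^2$-Betti numbers of a closed aspherical manifold to vanish~\cite[p.~232]{Asymptotic}. Since $\pi_1(M)$ is infinite, Poincar\'e duality and the $L^2$-Euler--Poincar\'e formula give
$$
b_2^{(2)}(M)=\chi(M)+2b_1^{(2)}(M)>0,
$$
so this question has a negative answer too. The $L^2$-Betti numbers are bounded above by a multiple of the integral foliated simplicial volume~\cite{Schmidt}. Hence the latter invariant can be positive for an aspherical manifold whose simplicial volume is zero.

By~\cite{Sauer}, the manifold $M$ has no amenable open cover of multiplicity at most $4$. In particular, $\pi_1(M)$ is not amenable. Since an abelian direct factor does not affect bounded cohomology, the products of $M$ with tori provide closed aspherical manifolds with non-amenable boundedly acyclic fundamental group in every dimension $n\geq4$.

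\subsection{Bounded characteristic classes}
The Euler class and the first Pontryagin class of $M$ are non-zero in $H^4(M)$, while $H^4_b(M)=0$. So neither class has a bounded representative. By~\cite{BFR} it follows that $M$ admits no immersed straightening, which shows that the method of that paper cannot be extended to all aspherical manifolds. By~\cite{KW}, $M$ carries no metric of non-positive curvature.

\begin{rem}
The comparison theorems for pairs in~\cite{FP} assume that the subspace is $\pi_1$-injective. Our construction necessarily takes place outside that setting. If $\partial_+W$ were $\pi_1$-injective in $W$, then its inclusion would be a homotopy equivalence, and we would have $\chi(M)=\chi(Y)=0$.
\end{rem}

\begin{rem}
We have not determined whether $\pi_1(M)$ is residually finite, nor whether the universal covering of $M$ is homeomorphic to $\R^4$. Our results therefore do not settle Question~\ref{gromov:quest} under either of these additional assumptions. They also do not address its $L^2$-version in odd dimensions.
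\end{rem}

\end{document}
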